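\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\e}{\varepsilon}
\renewcommand{\d}{\delta}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\subset}{\subseteq}
\newcommand{\eqdef}{\stackrel{\mathrm{def}}{=}}
\newcommand{\sfG}{\mathsf{G}}
\newcommand{\sfH}{\mathsf{H}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\SUBEXP}{\mathsf{SUBEXP}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\sgn}{sgn}

\title{Square-root-logarithmic thresholds for vertex separators, treewidth and vertex cover}
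\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fix $\d>0$ and put $\e=(\log n)^{-1/2+\d}$. We prove that, unless $\NP$ has subexponential algorithms, no quasi-polynomial time algorithm can tell whether an $n$-vertex graph falls into components of size at most $\e n$ after deleting $\e n$ vertices, or has an edge between every two disjoint sets of $\e n$ vertices. The exponent $1/2$ is optimal, by the Arora--Rao--Vazirani rounding technique. As a consequence, treewidth and balanced vertex separators cannot be approximated within $(\log n)^{1/2-\d}$. The same construction gives this bound for Odd Cycle Transversal and Min 2CNF Deletion, and it shows that Vertex Cover cannot be approximated within $2-(\log n)^{-1/2+\d}$. In each case the exponent matches that of a known polynomial time algorithm.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

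For two decades, the quantity $\sqrt{\log n}$ has marked the limit of what is known about approximating cuts. It enters through one geometric theorem, due to Arora, Rao and Vazirani~\cite{ARV09}, on well-separated subsets of metric spaces of negative type. Chang, Naor and Ren~\cite{CNR24} refined that theorem into a construction of random zero sets which, together with~\cite{NY18}, determines the integrality gap of the Goemans--Linial semidefinite program. Results of this kind measure a particular relaxation. They leave open whether $\sqrt{\log n}$ belongs to the underlying problems, or whether another algorithm could do much better. Here we settle this question, up to a factor of $(\log n)^{o(1)}$, for the main problems of this family that concern vertex cuts and directed cuts.

Section~\ref{sec:informal} summarizes the results. Section~\ref{sec:statements} states them precisely, and Section~\ref{sec:consequences} derives their algorithmic consequences. Earlier work and the ideas of the proof are discussed in Section~\ref{sec:history}.

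\subsection{Informal overview}\label{sec:informal}
Soon after its discovery, the rounding technique of~\cite{ARV09} was adapted to vertex separators and treewidth by Feige, Hajiaghayi and Lee~\cite{FHL08}, to directed cuts and Min 2CNF Deletion by Agarwal, Charikar, Makarychev and Makarychev~\cite{ACMM05}, and to Vertex Cover by Karakostas~\cite{Kar09}. The following table compares these algorithms with the impossibility results that we prove. In it, $\d>0$ is an arbitrary constant.

\medskip
\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{lll}
\hline
Problem & Achievable in polynomial time & Ruled out here\\ \hline
Treewidth & $O(\sqrt{\log n})$ \cite{FHL08} & $(\log n)^{1/2-\d}$\\
Balanced vertex separator (bicriteria) & $O(\sqrt{\log n})$ \cite{FHL08} & $(\log n)^{1/2-\d}$\\
Sparsest vertex cut & $O(\sqrt{\log n})$ \cite{FHL08} & $(\log n)^{1/2-\d}$\\
Directed balanced cut (bicriteria) & $O(\sqrt{\log n})$ \cite{ACMM05} & $(\log n)^{1/2-\d}$\\
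Min 2CNF Deletion & $O(\sqrt{\log n})$ \cite{ACMM05} & $(\log n)^{1/2-\d}$\\
Odd Cycle Transversal & $O(\sqrt{\log n})$ \cite{ACMM05} & $(\log n)^{1/2-\d}$\\
Vertex Cover & $2-\Omega(1/\sqrt{\log n})$ \cite{Kar09} & $2-(\log n)^{-1/2+\d}$\\ \hline
\end{tabular}
\end{center}
\medskip

The last column assumes that $\NP$ does not have subexponential algorithms, which follows from the Exponential Time Hypothesis. To our knowledge, the literature did not rule out a factor of $(\log n)^c$, for any fixed $c>0$, for any of the first six problems.

All seven results come from one construction. In the Hamming cube of dimension $R$, any two large sets are within distance about $\sqrt R$ of each other; this example shows that the theorem of~\cite{ARV09} is sharp. We build a graph which behaves like the $\sqrt R$-th power of such a cube when a given formula is unsatisfiable. When the formula is satisfiable, the graph falls apart after a fraction $R^{-1/2+o(1)}$ of its vertices is deleted. The graph has $\exp(R^{1+o(1)})$ vertices, and this accounts for the exponent $1/2$.

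\subsection{Detailed statements and background}\label{sec:statements}
Graphs are finite, simple and unweighted unless stated otherwise.\footnote{Logarithms are natural. We write $a\lesssim b$ when $a\le Cb$ for a universal constant $C$, and $[\ell]=\{1,\ldots,\ell\}$. Statements about algorithms on $n$-vertex graphs refer to all sufficiently large $n$.} We call an algorithm \emph{efficient} if it is deterministic and runs in time $\exp((\log n)^{O(1)})$ on inputs of size $n$. Set
$$
\SUBEXP\eqdef\bigcap_{\alpha>0}\mathsf{DTIME}\big(2^{N^\alpha}\big).
$$

\begin{theorem}\label{thm:main}
Fix $0<\d<1/2$ and write $\e=(\log n)^{-1/2+\d}$. Unless $\NP\subset\SUBEXP$, no efficient algorithm distinguishes between the following two kinds of $n$-vertex graphs $\sfG$.
\begin{enumerate}[(i)]
\item There is a set $D$ of at most $\e n$ vertices such that each component of $\sfG-D$ has at most $\e n$ vertices.
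\item Any two disjoint sets, each with at least $\e n$ vertices, are joined by an edge.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:bipartite}
Fix $0<\d<1/2$ and write $\e=(\log n)^{-1/2+\d}$. Unless $\NP\subset\SUBEXP$, no efficient algorithm distinguishes between the following two kinds of $n$-vertex graphs $\sfG$.
\begin{enumerate}[(i)]
\item There is a set $D$ of at most $\e n$ vertices such that $\sfG-D$ is bipartite.
\item Each independent set has fewer than $\e n$ vertices.
\end{enumerate}
\end{theorem}

If $\e$ is instead a small constant multiple of $1/\sqrt{\log n}$, then both tasks can be done in polynomial time, by~\cite{FHL08} and~\cite{ACMM05} respectively. So neither exponent can be improved.

\subsection{Algorithmic consequences}\label{sec:consequences}

\subsubsection{Separators and treewidth}
Let $0<c\le1/2$. A set $D$ of vertices of an $n$-vertex graph $\sfG$ is a \emph{$c$-separator} if each component of $\sfG-D$ has at most $(1-c)n$ vertices. A \emph{vertex cut} is a partition $(A,D,B)$ of the vertices with no edge between $A$ and $B$, and with $A\cup D$ and $B\cup D$ nonempty. Its sparsity is $|D|/(|A\cup D|\,|B\cup D|)$. In a directed graph with arc weights, a set of vertices is \emph{$c$-balanced} if both it and its complement contain at least a $c$-fraction of the vertices. Its cost is the weight of the arcs that leave it.

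\begin{theorem}\label{thm:separators}
Fix $0<\d,c<1/2$ and write $\rho=(\log n)^{1/2-\d}$. Unless $\NP\subset\SUBEXP$, no efficient algorithm performs any of the following tasks on $n$-vertex inputs.
\begin{enumerate}[(a)]
\item Find a $c$-separator that is at most $\rho$ times larger than the smallest $\frac12$-separator.
\item Approximate the treewidth, or the pathwidth, within a factor of $\rho$.
\item Find a vertex cut whose sparsity is at most $\rho$ times the minimum.
\item Find a $c$-balanced set in a directed graph whose cost is at most $\rho$ times that of the cheapest $\frac13$-balanced set.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:separators} assuming Theorem~\ref{thm:main}]
Use Theorem~\ref{thm:main} with $\d/2$ in place of $\d$, so that $\rho\e\to0$. We first check that in case~(ii), for every $0<c\le 1/2$,
\begin{equation}\label{eq:no-separator}
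\text{each $c$-separator has more than $(c-3\e)n$ vertices.}
\end{equation}
Suppose that a $c$-separator $D$ is not that large. Then at least $3\e n$ vertices of $\sfG-D$ lie outside its largest component. If that component has at least $\e n$ vertices, then (ii) fails. Otherwise, some union of components has between $\e n$ and $2\e n$ vertices, and (ii) fails again. In case~(i) there is a $\frac12$-separator of size at most $\e n$, so (a) follows.

In case~(i), the sets $D\cup K$, where $K$ ranges over the components of $\sfG-D$, form a path decomposition of width at most $2\e n$. A graph of treewidth $w$ has a $\frac12$-separator of size at most $w+1$~\cite{RS86}, so in case~(ii) the treewidth is at least $n/3$. Since treewidth is at most pathwidth, this proves~(b).

For (c), apply the supposed algorithm to get $(A,D,B)$ with $|A|\le|B|$. Repeat on the graph induced on $B$, until fewer than $n/2$ vertices remain. The union of the sets $D$ is a $\frac12$-separator. In case~(i), an induced subgraph with $n'\ge n/2$ vertices has a vertex cut of sparsity at most $\e n/(n'/3)^2\le18\e/n'$, obtained by dividing the small components evenly between the two sides. So each round gives $|D|\le18\rho\e|A\cup D|$, and the separator has at most $18\rho\e n=o(n)$ vertices. By~\eqref{eq:no-separator}, this cannot happen in case~(ii).

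For (d), replace each vertex $v$ by two vertices and an arc $v^-\to v^+$ of weight $1$. Add an arc $v^+\to w^-$ of weight $n$ whenever $w=v$ or $w$ is adjacent to $v$. A set $S$ that no arc of weight $n$ leaves corresponds to a partition $(A,D,B)$ with no edge between $A=\{v:v^+\in S\}$ and $B=\{v:v^-\notin S\}$, and conversely. Its cost is $|D|$, its size is $2|A|+|D|$, and its complement has size $2|B|+|D|$. In case~(i), there is thus a $\frac13$-balanced set of cost at most $\e n$. In case~(ii) we have $\min\{|A|,|B|\}<\e n$, so every $c$-balanced set costs at least $2(c-\e)n$.
\end{proof}

\subsubsection{Vertex covers, odd cycles and 2CNF formulas}
Odd Cycle Transversal asks for a smallest set of vertices whose deletion leaves a bipartite graph. Min 2CNF Deletion asks for an assignment to the $n$ variables of a 2CNF formula that violates as few clauses as possible, where clauses may be repeated.

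\begin{theorem}\label{thm:cover}
Fix $0<\d<1/2$. Unless $\NP\subset\SUBEXP$, no efficient algorithm approximates Odd Cycle Transversal or Min 2CNF Deletion within $(\log n)^{1/2-\d}$, or Vertex Cover within $2-(\log n)^{-1/2+\d}$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:cover} assuming Theorem~\ref{thm:bipartite}]
Use Theorem~\ref{thm:bipartite} with $\d/2$ in place of $\d$. The smallest odd cycle transversal has at most $\e n$ vertices in case~(i), and more than $(1-2\e)n$ in case~(ii). The smallest vertex cover has at most $(1+\e)n/2$ vertices in case~(i), and more than $(1-\e)n$ in case~(ii). The ratio of the last two bounds is at least $2-4\e$.

For Min 2CNF Deletion, introduce variables $a_v,b_v$ and the clause $a_v\vee b_v$ for each vertex $v$. For each edge $\{v,w\}$, include $n$ copies of $\neg a_v\vee\neg a_w$ and $n$ copies of $\neg b_v\vee\neg b_w$. An assignment that satisfies all the edge clauses describes two independent sets, and it violates one clause for each vertex outside their union. So the optimum equals the size of the smallest odd cycle transversal.
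\end{proof}

Our graphs have very large degrees, so a small vertex separator in them need not give a small edge cut. In particular, Theorem~\ref{thm:main} does not answer the following question about the problem treated in~\cite{CNR24}.

\begin{question}
Is it hard to approximate Sparsest Cut in undirected graphs within $(\log n)^{1/2-\d}$ for every $\d>0$?
\end{question}

\section{History and proof overview}\label{sec:history}

Under the Unique Games Conjecture, Khot and Regev~\cite{KR08} ruled out every constant factor below $2$ for Vertex Cover, and Bansal and Khot~\cite{BK09} proved the version of Theorem~\ref{thm:bipartite} in which $\e$ is a constant. A quantitative strengthening of that conjecture gives hardness of order $\log\log n$ for Min 2CNF Deletion~\cite{CKKRS06}. Under the Small Set Expansion Hypothesis, treewidth is hard to approximate within any constant~\cite{WAPL14}. Under the same hypothesis, vertex expansion in graphs of constant degree $d$ is hard to approximate within a factor of order $\sqrt{\log d}$~\cite{LRV13}.

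Preprints of OpenAI recently established, assuming only $\mathsf P\ne\NP$, hardness within every constant factor for uniform Sparsest Cut~\cite{OAI26a} and for Min UnCut~\cite{OAI26b}, and within every constant factor below $2$ for Vertex Cover~\cite{OAI26c}. Bonnet~\cite{Bon26} deduced constant-factor hardness of treewidth from~\cite{OAI26a}. Our complexity assumption is stronger than theirs, and in return we obtain the correct power of $\log n$.

\subsection{Expansion profiles}
Throughout, $\mu$ denotes the uniform probability measure on whichever finite set is under discussion, and expectations are taken with respect to it. A bipartite graph $\sfH=(V,U)$ has nonempty sides $V$ and $U$, and its size is $|\sfH|=|V|+|U|$. We write $v\sim u$ for adjacency, and $\Gamma(S)\subset U$ for the neighborhood of $S\subset V$. The \emph{expansion profile} of $\sfH$ is
$$
\psi_\sfH(\sigma)\eqdef\min\big\{\mu(\Gamma(S)):\ S\subset V,\ \mu(S)\ge\sigma\big\},\qquad 0<\sigma\le1.
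$$
It does not change when each vertex of $V$ is replaced by the same number of twins.

Our only external input is the following theorem of Khot and Saket~\cite{KS16}, which builds on Khot's quasi-random PCP~\cite{Kho06}. We quote it in the form of the reduction that proves it.

\begin{theorem}[Khot--Saket]\label{thm:KS}
For all $0<\alpha,\tau,\gamma<1$ there are $0<\beta\le1$ and a deterministic algorithm with the following property. Given a 3CNF formula of length $N$, it runs in time $2^{O(N^\alpha)}$ and outputs a bipartite graph $\sfH$. If the formula is satisfiable, then $\psi_\sfH(\beta)\le\gamma$. Otherwise, $\psi_\sfH(\tau\beta)\ge1-\tau$.
\end{theorem}

All the parameters here are constants, and $\beta$ may be far smaller than any given power of $\gamma$.

\subsection{A Hamming graph with covered changes}
A sequence $w=(w_1,\ldots,w_t)\in U^t$ \emph{covers} $v\in V$ if $v\sim w_i$ for some $i\in[t]$. The graphs in Theorems~\ref{thm:main} and~\ref{thm:bipartite} come from the following relation.

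\begin{definition}\label{def:relation}
For a bipartite graph $\sfH=(V,U)$ and integers $r,t\ge0$, let $\Omega_{r,t}\eqdef V^r\times U^t$. Write $(x,w)\approx(x',w')$ if, for every $j\in[r]$ with $x_j\ne x_j'$, the sequence $w'$ covers $x_j$ and the sequence $w$ covers $x_j'$.
\end{definition}

This relation is reflexive and symmetric. When $\sfH$ expands well, each entry of $w$ can pay for a nearly arbitrary change in one coordinate of $x$. We then recover the usual concentration of measure for the Hamming distance.

\begin{prop}\label{prop:concentration}
Let $R,z\in\N$ and $0<\sigma\le e^{-z/\sqrt R}/(6R)$. Suppose that $\psi_\sfH(\sigma)>1-\sigma$. If $A,B\subset\Omega_{R,z}$ satisfy
$$
\mu(A)\mu(B)>e^{1-z/\sqrt R},
$$
then $\omega\approx\omega'$ for some $\omega\in A$ and $\omega'\in B$.
\end{prop}

Suppose instead that some $S\subset V$ has $\mu(S)=p$ and $\mu(\Gamma(S))=q$. Take $R$ slightly larger than $1/p$, so that most $x\in V^R$ have an entry in $S$. Take $z$ slightly larger than $\sqrt R$. Delete from $\Omega_{R,z}$ the pairs $(x,w)$ for which $w$ has an entry in $\Gamma(S)$; their measure is at most $zq\approx q/\sqrt p$. Among the remaining pairs, the relation $\approx$ preserves the entries of $x$ that belong to $S$, so $\Omega_{R,z}$ falls apart. Also, $\log|\Omega_{R,z}|$ is roughly $R\log|V|$. To reach the exponent $1/2$ we therefore need
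\begin{equation}\label{eq:wish}
q\le p^{1-o(1)}\qquad\text{and}\qquad\log|\sfH|\le p^{-o(1)}.
\end{equation}

\subsection{Amplifying the profile}
We get from Theorem~\ref{thm:KS} to~\eqref{eq:wish} in two steps. The first makes the planted set almost as large as its neighborhood, at a constant scale.

\begin{prop}\label{prop:balance}
Fix an integer $k\ge2$ and $0<\beta\le1$. Put $\tau=1/(64k^5)$ and $\gamma=\tau/(2k)$. There is a polynomial time map $\sfH\mapsto\sfH'$ between bipartite graphs such that
\begin{align}
\psi_\sfH(\beta)\le\gamma&\implies\psi_{\sfH'}(1/2)\le1/2+1/k,\label{eq:balance-yes}\\
\psi_\sfH(\tau\beta)\ge1/2&\implies\psi_{\sfH'}(1/k)\ge1-1/k.\label{eq:balance-no}
\end{align}
The left side of $\sfH'$ has at least two vertices.
\end{prop}

With Theorem~\ref{thm:KS}, this already gives strong hardness for balanced bicliques, of the kind that Manurangsi~\cite{Man18} derived from the Small Set Expansion Hypothesis. The second step carries this gap to a small scale.

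\begin{prop}\label{prop:shrink}
Let $\ell\ge2$ and $J\ge1$ be integers, and put $k=\ell^\ell$ and $b=\lceil10Je^{9J/\ell}\rceil$. From $\sfH=(V,U)$ one can construct a bipartite graph $\sfH'=(V^J,U')$ with $|U'|=(\ell|U|)^{bJ}$, in time polynomial in $|\sfH'|$, such that
\begin{align}
\psi_\sfH(1/2)\le1/2+1/k&\implies\psi_{\sfH'}(2^{-J})\le be^{4J/\ell}2^{-J},\label{eq:shrink-yes}\\
\psi_\sfH(1/k)\ge1-1/k&\implies\psi_{\sfH'}(2^{-10J})>1-2^{-10J}.\label{eq:shrink-no}
\end{align}
\end{prop}

The order of the steps matters. Proposition~\ref{prop:balance} is very wasteful, but it is applied with constant parameters and costs only a constant factor in $\log|\sfH|$. Proposition~\ref{prop:shrink} is applied with growing $J$, and it loses only a factor of $2^{O(J/\ell)}$, where $\ell$ is as large as we please.

Several of the ingredients are classical. Alternating OR and AND products is familiar from~\cite{Val84}, and graph products were used to amplify inapproximability in~\cite{BS92,Kho06}. The use of long lists of rare conjunctions was suggested to us by the reduction in~\cite{OAI26a}. Proposition~\ref{prop:balance} rests on the tradeoff between vertex and edge boundaries that is due to Margulis~\cite{Mar74} and Talagrand~\cite{Tal93}. Proposition~\ref{prop:concentration} adapts Talagrand's induction on the number of coordinates~\cite{Tal95}. We prove the forms of these tools that we need.

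\section{Probabilistic groundwork}\label{sec:groundwork}

Juxtaposition denotes concatenation of sequences. The first lemma is a variant, for symmetric functions, of the isoperimetric inequality of~\cite{Tal93}.

\begin{lemma}\label{lem:talagrand}
Let $V$ be a finite set, and let $F:V^r\to[0,1]$ be invariant under permutations of the coordinates. For $y\in V^{r-1}$, let $s(y)$ be the standard deviation of $v\mapsto F(yv)$. Then
$$
\Var F\le\sqrt r\,\E s.
$$
\end{lemma}

\begin{proof}
Let $y_1,\ldots,y_r$ be independent and uniform. Let $s_j$ be the conditional standard deviation of $\E[F\mid y_1,\ldots,y_j]$ given $y_{<j}=(y_1,\ldots,y_{j-1})$. Since martingale differences are orthogonal, $\Var F=\sum_{j=1}^r\E s_j^2$.

Condition on $y_{<j}$. For $i=j,\ldots,r$, the function $\E[F\mid y_{<j},y_i]-\E[F\mid y_{<j}]$ is the orthogonal projection of $F$ onto the mean-zero functions of $y_i$. These subspaces are mutually orthogonal, and by symmetry each projection has norm $s_j$. Hence
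$$
(r-j+1)s_j^2\le\Var(F\mid y_{<j})\le\tfrac14.
$$
Next, the standard deviation in the variable $y_j$ is a seminorm, so averaging $F$ over $y_{j+1},\ldots,y_r$ cannot increase it on average. By symmetry, this gives $\E s_j\le\E s$. Therefore
\[
\Var F\le\sum_{j=1}^r\frac{\E s_j}{2\sqrt{r-j+1}}\le\sqrt r\,\E s.\qedhere
\]
\end{proof}

The product $\sfH_1\times\sfH_2$ of bipartite graphs $\sfH_i=(V_i,U_i)$ has sides $V_1\times V_2$ and $U_1\times U_2$. In it, $(v_1,v_2)\sim(u_1,u_2)$ if $v_1\sim u_1$ and $v_2\sim u_2$. The next lemma is a standard tensorization argument.

\begin{lemma}\label{lem:tensor}
Let $0<\zeta\le1$ and $c_1,c_2>0$. Suppose that $\mu(\Gamma(S))\ge c_i\mu(S)^\zeta$ for all $S\subset V_i$ and $i\in\{1,2\}$. Then $\mu(\Gamma(S))\ge c_1c_2\mu(S)^\zeta$ for all $S\subset V_1\times V_2$.
\end{lemma}

\begin{proof}
For $f:V_1\to[0,\infty)$ and $u\in U_1$, put $f^*(u)=\max_{v\sim u}f(v)$, where an empty maximum is $0$. By the triangle inequality in $L_{1/\zeta}(\mu)$,
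$$
\E f^*=\int_0^\infty\mu\big(\Gamma(\{f>t\})\big)\,dt\ge c_1\int_0^\infty\big\|\mathbf 1_{\{f>t\}}\big\|_{1/\zeta}\,dt\ge c_1\|f\|_{1/\zeta}.
$$
Given $S\subset V_1\times V_2$, let $S_v\subset V_2$ be its slice at $v\in V_1$, and take $f(v)=\mu(S_v)^\zeta$. The slice of $\Gamma(S)$ at $u$ contains $\Gamma(S_v)$ for every $v\sim u$, so its measure is at least $c_2f^*(u)$. Thus $\mu(\Gamma(S))\ge c_1c_2\|f\|_{1/\zeta}=c_1c_2\mu(S)^\zeta$.
\end{proof}

\begin{lemma}\label{lem:cross}
Suppose that $\psi_\sfH(\sigma)>1-\sigma$, and that $P,P'\subset V\times U$ both have measure at least $2\sigma$. Then there are $(v,u)\in P$ and $(v',u')\in P'$ with $v\sim u'$ and $v'\sim u$.
\end{lemma}

\begin{proof}
The hypothesis gives an edge between any subset of $V$ and any subset of $U$ that both have measure at least $\sigma$. The set of $v\in V$ whose slice $\{u:(v,u)\in P\}$ has measure at least $\sigma$ itself has measure at least $\sigma$. The same holds for the set of $u'\in U$ whose slice $\{v':(v',u')\in P'\}$ has measure at least $\sigma$. Choose adjacent $v$ and $u'$ from these two sets. Then choose adjacent $u$ and $v'$ from their slices.
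\end{proof}

\section{Proof of Proposition~\ref{prop:balance}}

Write $\sfH=(V,U)$ and define
$$
m\eqdef\lceil1/\beta\rceil,\qquad Q\eqdef4km,\qquad h\eqdef64k^5=1/\tau.
$$
Note that $1\le Q\beta\le8k$. Replace each vertex of $V$ by $Q$ twins, so that $Q$ divides $|V|$. Let $L$ be the least integer with $(1-1/Q)^L\le1/2$. Then $1\le L\le Q$.

The graph $\sfH'$ has sides $V^L$ and $V^{L+m}\times U^h$. We join $x$ to $(y,w)$ if every entry of $x$ is an entry of $y$ or is covered by $w$. Since $L,m,h$ are constants, this takes polynomial time.

\begin{proof}[Proof of~\eqref{eq:balance-yes}]
There is $S\subset V$ with $\mu(S)=1/Q$ and $\mu(\Gamma(S))\le\gamma$. Let $S'\subset V^L$ consist of the sequences that have an entry in $S$, so that $\mu(S')\ge1/2$. If $(y,w)$ has a neighbor in $S'$, then $y$ has an entry in $S$ or $w$ has an entry in $\Gamma(S)$. By the minimality of $L$,
\[
\mu(\Gamma(S'))\le1-\Big(1-\frac1Q\Big)^{L-1}+\frac{m+1}Q+h\gamma\le\frac12+\frac1{2k}+\frac1{2k}.\qedhere
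\]
\end{proof}

\begin{proof}[Proof of~\eqref{eq:balance-no}]
Fix $S'\subset V^L$ with $\mu(S')\ge1/k$. For finite sequences $y$ over $V$ and $w$ over $U$, set $F(y,w)=1$ if there is $x\in S'$ each of whose entries is an entry of $y$ or is covered by $w$. Set $F(y,w)=0$ otherwise. The function $F$ is symmetric in the entries of $y$, and it does not decrease when either sequence is extended. Let $\pi(r,t)$ be its mean over $V^r\times U^t$. We must show that $\pi(L+m,h)\ge1-1/k$.

Define the set of pivotal vertices and its measure by
$$
P(y,w)\eqdef\big\{v\in V:\ F(yv,w)>F(y,w)\big\},\qquad\xi(y,w)\eqdef\mu\big(P(y,w)\big).
$$
If $u\in\Gamma(P(y,w))$, then $wu$ covers a pivotal vertex, so $F(y,wu)>F(y,w)$. When $\xi(y,w)\ge\tau\beta$, at least half of the vertices $u\in U$ have this property. Hence, for uniform $(y,w)\in V^r\times U^t$,
\begin{equation}\label{eq:increments}
\E\xi=\pi(r+1,t)-\pi(r,t)\qquad\text{and}\qquad\Pr[\xi\ge\tau\beta]\le2\big(\pi(r,t+1)-\pi(r,t)\big).
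\end{equation}

Suppose that $L\le r<L+m$ and $0\le t<h$, and fix $w\in U^t$. The function $F(\cdot,w)$ on $V^{r+1}$ has mean $\theta(w)\ge1/k$, because it equals $1$ whenever the first $L$ entries form a member of $S'$. Its variance is therefore at least $(1-\theta(w))/k$. For $y\in V^r$, the standard deviation of $v\mapsto F(yv,w)$ is at most $\sqrt{\xi(y,w)}$. Apply Lemma~\ref{lem:talagrand} and average over $w$. Since $r+1\le2Q$, we get
\begin{equation}\label{eq:margulis}
\frac{1-\pi(L+m,h)}k\le\frac{1-\pi(r+1,t)}k\le\sqrt{2Q}\,\E\sqrt\xi.
\end{equation}

Now choose $r$ and $t$ independently and uniformly from the above ranges as well. The differences in~\eqref{eq:increments} telescope, so under this enlarged distribution $\E\xi\le1/m$ and $\Pr[\xi\ge\tau\beta]\le2/h$. By Cauchy--Schwarz,
$$
\E\sqrt\xi\le\sqrt{\tau\beta}+\sqrt{\E\xi\cdot\Pr[\xi\ge\tau\beta]}\le\sqrt{\tau\beta}+\sqrt{\frac2{mh}}.
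$$
Substituting this into the average of~\eqref{eq:margulis} gives
\[
\frac{1-\pi(L+m,h)}k\le\sqrt{2Q\tau\beta}+\sqrt{\frac{4Q}{mh}}\le2\sqrt{\frac{16k}h}=\frac1{k^2}.\qedhere
\]
\end{proof}

\section{Proof of Proposition~\ref{prop:shrink}}

We first add right vertices that are adjacent to everything, so that very small sets also expand. Let $\sfH^+$ have sides $V$ and $U\times[\ell]$, with $v\sim(u,i)$ if $i=1$ or $v\sim u$. Denote its neighborhoods by $\Gamma^+$. For nonempty $S\subset V$,
\begin{equation}\label{eq:universal}
\mu(\Gamma^+(S))=\frac1\ell+\Big(1-\frac1\ell\Big)\mu(\Gamma(S)).
\end{equation}
Let $\mathsf K=(V^J,W)$ be the product of $J$ copies of $\sfH^+$. The graph $\sfH'$ has sides $V^J$ and $U'=W^b$. We join $x\in V^J$ to a sequence in $W^b$ if that sequence covers $x$ in $\mathsf K$.

\begin{proof}[Proof of~\eqref{eq:shrink-yes}]
Take $S\subset V$ with $\mu(S)\ge1/2$ and $\mu(\Gamma(S))\le1/2+1/k$. By~\eqref{eq:universal},
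$$
\mu(\Gamma^+(S))\le\frac12+\frac2\ell\le\frac12e^{4/\ell}.
$$
So $S^J$ has measure at least $2^{-J}$, and its neighborhood in $\mathsf K$ has measure at most $e^{4J/\ell}2^{-J}$. Passing to $\sfH'$ multiplies the latter bound by at most $b$.
\end{proof}

\begin{proof}[Proof of~\eqref{eq:shrink-no}]
If $0<\mu(S)\le1/k$, then~\eqref{eq:universal} gives $\mu(\Gamma^+(S))\ge1/\ell=k^{-1/\ell}\ge\mu(S)^{1/\ell}$. If $\mu(S)\ge1/k$, then $\mu(\Gamma^+(S))\ge1-1/k\ge e^{-2/\ell}$. Thus every $S\subset V$ satisfies
$$
\mu(\Gamma^+(S))\ge e^{-2/\ell}\mu(S)^{1/\ell}.
$$
By Lemma~\ref{lem:tensor}, any subset of $V^J$ of measure at least $2^{-10J}$ has a neighborhood in $\mathsf K$ of measure at least $e^{-2J/\ell}2^{-10J/\ell}\ge e^{-9J/\ell}$. A uniform element of $W^b$ avoids that neighborhood with probability at most
\[
\exp\big(-be^{-9J/\ell}\big)\le e^{-10J}<2^{-10J}.\qedhere
\]
\end{proof}

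\section{Proof of Proposition~\ref{prop:concentration}}

Call $A,B\subset\Omega_{r,t}$ \emph{unrelated} if there are no $\omega\in A$ and $\omega'\in B$ with $\omega\approx\omega'$. Put $\lambda=1/\sqrt R$. We prove by induction on $r$ that, for $0\le r\le R$ and $0\le t\le z$, unrelated sets $A,B\subset\Omega_{r,t}$ satisfy
\begin{equation}\label{eq:induction}
\mu(A)\mu(B)\le e^{\lambda^2r-\lambda t}.
\end{equation}
The case $(r,t)=(R,z)$ is the proposition.

If $r=0$, then all pairs are related, so $A$ or $B$ is empty. If $t=0$, then the right hand side of~\eqref{eq:induction} is at least $1$. Assume therefore that $r,t\ge1$, and write $M=e^{\lambda^2(r-1)-\lambda t}$.

For $(v,u)\in V\times U$, define
$$
a(v,u)\eqdef\mu\big(\{(x,w)\in\Omega_{r-1,t-1}:\ (xv,wu)\in A\}\big),
$$
and define $b(v,u)$ from $B$ in the same way. The slices of $A$ and $B$ at a common last entry $v\in V$ are unrelated subsets of $\Omega_{r-1,t}$. By the induction hypothesis,
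\begin{equation}\label{eq:same}
\big(\E_ua(v,u)\big)\big(\E_ub(v,u)\big)\le M\qquad\text{for all }v\in V.
\end{equation}
If $v\sim u'$ and $v'\sim u$, then the slice of $A$ at $(v,u)$ and the slice of $B$ at $(v',u')$ are unrelated subsets of $\Omega_{r-1,t-1}$. Indeed, a related pair in these slices would extend to a related pair in $A\times B$, since $u'$ covers $v$ and $u$ covers $v'$. Hence
\begin{equation}\label{eq:crossed}
a(v,u)\,b(v',u')\le e^\lambda M\qquad\text{whenever }v\sim u'\text{ and }v'\sim u.
\end{equation}

Let $a_0$ be the largest number with $\mu(\{a\ge a_0\})\ge2\sigma$, so that $\mu(\{a>a_0\})<2\sigma$. Define $b_0$ likewise. Lemma~\ref{lem:cross} and~\eqref{eq:crossed} give $a_0b_0\le e^\lambda M$. We can therefore choose positive numbers $a_1\ge a_0$ and $b_1\ge b_0$ with $a_1b_1=e^\lambda M$. Set
$$
f(v)\eqdef\E_u\min\Big\{\frac{a(v,u)}{a_1},1\Big\},\qquad g(v)\eqdef\E_u\min\Big\{\frac{b(v,u)}{b_1},1\Big\}.
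$$
These functions take values in $[0,1]$, and $fg\le e^{-\lambda}$ by~\eqref{eq:same}. Since $(1-f)(1-g)\ge0$, it follows that $f+g\le1+e^{-\lambda}$. Consequently,
\begin{equation}\label{eq:cosh}
a_1b_1\,\E f\,\E g\le e^\lambda M\Big(\frac{1+e^{-\lambda}}2\Big)^2=M\cosh^2\frac\lambda2\le Me^{\lambda^2/4}.
\end{equation}

The truncations alter $a$ and $b$ only on sets of measure less than $2\sigma$, and $0\le a,b\le1$. So $0\le\mu(A)-a_1\E f\le2\sigma$ and $0\le\mu(B)-b_1\E g\le2\sigma$. The assumption on $\sigma$ gives $4\sigma\le\frac23\lambda^2e^{-\lambda z}\le\frac23\lambda^2M$. Together with~\eqref{eq:cosh}, this yields
$$
\mu(A)\mu(B)\le a_1b_1\,\E f\,\E g+4\sigma\le M\Big(e^{\lambda^2/4}+\frac23\lambda^2\Big)\le Me^{\lambda^2},
$$
which is~\eqref{eq:induction}.\qed

\section{Proof of Theorem~\ref{thm:main} and Theorem~\ref{thm:bipartite}}

\subsection{The reduction}
Given $0<\d<1/2$, define
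$$
\ell\eqdef\Big\lceil\frac{21}\d\Big\rceil\ge43,\qquad k\eqdef\ell^\ell,\qquad\tau\eqdef\frac1{64k^5},\qquad\gamma\eqdef\frac\tau{2k}.
$$
Fix also $0<\alpha<1$. Given a 3CNF formula of length $N$, apply Theorem~\ref{thm:KS} and then Proposition~\ref{prop:balance}. The result is a bipartite graph $\sfH_1$ with $\log|\sfH_1|=O(N^\alpha)$. It satisfies the hypothesis of~\eqref{eq:shrink-yes} if the formula is satisfiable, and that of~\eqref{eq:shrink-no} otherwise.

Let $J$ be the least integer such that
$$
J\ge J_0\qquad\text{and}\qquad2^{J/\ell}\ge\log(\ell|\sfH_1|).
$$
Here $J_0$ depends only on $\ell$, and is large enough for the estimates below. Let $\sfH_2=(V_2,U)$ be the output of Proposition~\ref{prop:shrink} on $\sfH_1$, and let $b$ be as in that proposition. Note that $|V_2|\ge2^J$. Replace each left vertex by two twins, to obtain $\sfH=(V,U)$ with $V=V_2\times\{-1,1\}$. Finally, set
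$$
R\eqdef J2^J,\qquad z\eqdef\big\lceil2J\sqrt R\,\big\rceil,\qquad\Omega\eqdef V^R\times U^z,\qquad n\eqdef|\Omega|.
$$

Let $\iota:\Omega\to\Omega$ be the involution that reverses the signs of all $R$ entries in $V$. It preserves the relation $\approx$ of Definition~\ref{def:relation}. We define two graphs on $\Omega$. Distinct $\omega,\omega'$ are adjacent in $\sfG_1$ if $\omega\approx\omega'$, and they are adjacent in $\sfG_2$ if $\omega\approx\iota\omega'$. Both graphs can be written down from $\sfH$ in time polynomial in $n$.

We have
\begin{equation}\label{eq:zb}
zb\lesssim J^{5/2}2^{J/2}e^{9J/\ell}.
\end{equation}
As $9/\ell<\frac12\log2$, this gives $zb\le R$ for $J\ge J_0$. Therefore
\begin{equation}\label{eq:size}
\log n\le(R+zb)J\log(\ell|\sfH_1|)\le2J^22^{(1+1/\ell)J}\le2^{(1+2/\ell)J}.
\end{equation}
Since $\d\ge21/\ell$, we have $(1+2/\ell)(1/2-\d)\le1/2-20/\ell$. So $\e=(\log n)^{-1/2+\d}$ satisfies
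\begin{equation}\label{eq:eps}
\e\ge2^{-(1/2-20/\ell)J}\ge4\cdot2^{-J}.
\end{equation}

\subsection{Satisfiable formulas}
By~\eqref{eq:shrink-yes}, there is $S_2\subset V_2$ of measure at least $2^{-J}$ whose neighborhood has measure at most $be^{4J/\ell}2^{-J}$. As $|V_2|\ge2^J$, we may pass to a subset and assume also that $\mu(S_2)\le2^{1-J}$. Put $S=S_2\times\{-1,1\}$.

Let $D\subset\Omega$ consist of the pairs $(x,w)$ such that $x$ has no entry in $S$, or $w$ has an entry in $\Gamma(S)$. By~\eqref{eq:zb} and~\eqref{eq:eps}, and since $13<20\log2$,
$$
\mu(D)\le(1-2^{-J})^R+zbe^{4J/\ell}2^{-J}\le e^{-J}+O\big(J^{5/2}e^{13J/\ell}2^{-J/2}\big)\le2^{-(1/2-20/\ell)J}\le\e.
$$
For $\omega=(x,w)\notin D$, let $j(\omega)$ be the least index $j$ with $x_j\in S$, and let $\sgn(\omega)$ be the sign of that entry.

Suppose that $\omega=(x,w)$ and $\omega'=(x',w')$ lie outside $D$ and that $\omega\approx\omega'$. Neither $w$ nor $w'$ covers any element of $S$. So $x_j=x'_j$ whenever either of these entries belongs to $S$. In particular,
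\begin{equation}\label{eq:invariants}
j(\omega)=j(\omega')\qquad\text{and}\qquad\sgn(\omega)=\sgn(\omega').
\end{equation}
Each level set of $j(\cdot)$ has measure at most $\mu(S)\le2^{1-J}\le\e$. By~\eqref{eq:invariants}, each component of $\sfG_1-D$ lies in one such level set. Thus $\sfG_1$ satisfies (i) of Theorem~\ref{thm:main}.

The involution $\iota$ preserves $D$ and reverses $\sgn$. By~\eqref{eq:invariants}, the endpoints of every edge of $\sfG_2-D$ therefore have opposite signs. Thus $\sfG_2$ satisfies (i) of Theorem~\ref{thm:bipartite}.

\subsection{Unsatisfiable formulas}
By~\eqref{eq:shrink-no}, we have $\psi_\sfH(\sigma)>1-\sigma$ for $\sigma=2^{-10J}$. Since $2J\le z/\sqrt R\le2J+1$, for $J\ge2$ we have
$$
\sigma\le\frac{e^{-2J-1}}{6J2^J}\le\frac{e^{-z/\sqrt R}}{6R}\qquad\text{and}\qquad e^{1-z/\sqrt R}\le e^{1-2J}<4^{-J}.
$$
By Proposition~\ref{prop:concentration}, any two subsets of $\Omega$ of measure at least $2^{-J}$ contain a related pair. In view of~\eqref{eq:eps}, the graph $\sfG_1$ satisfies (ii) of Theorem~\ref{thm:main}.

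Next, let $I\subset\Omega$ have measure at least $\e$. By~\eqref{eq:eps}, it contains disjoint sets $A$ and $B$, each of measure at least $2^{-J}$. The sets $A$ and $\iota B$ contain a related pair, which gives an edge of $\sfG_2$ inside $I$. Thus $\sfG_2$ satisfies (ii) of Theorem~\ref{thm:bipartite}.

\subsection{Running time}
By~\eqref{eq:size} and the choice of $J$, we have $\log n=O(N^{\alpha(\ell+2)})$. Suppose that one of the two distinguishing tasks could be done in time $\exp((\log n)^C)$ for some $C\ge1$. Then satisfiability could be decided in time $\exp(O(N^{\alpha(\ell+2)C}))$. The numbers $\ell$ and $C$ do not depend on $\alpha$, which is arbitrary. Hence 3SAT, and with it all of $\NP$, would lie in $\SUBEXP$. This proves both theorems.\qed

\begin{remark}
After the appeal to Theorem~\ref{thm:KS}, our reduction is deterministic and takes quasi-polynomial time. So a polynomial time version of Theorem~\ref{thm:KS} would give all of our results under the weaker assumption that $\NP$ has no quasi-polynomial time algorithms.
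\end{remark}

\end{document}
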